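\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Thick damping in negative curvature]{Exponential decay for Klein-Gordon equations with thick damping on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the damped Klein-Gordon equation on simply connected manifolds of bounded geometry and pinched negative curvature, in any dimension. We show that the energy of smooth data decays at a uniform rate if and only if the damping is thick, meaning that its integrals over balls of some fixed radius are bounded from below. The rate is exponential for Lipschitz dampings. It is stretched exponential for bounded dampings, for which exponential decay can fail. We also show that the Schr\"odinger equation with a bounded potential is observable from a measurable set, in any time, exactly when the set is thick. The proofs rest on Morawetz estimates weighted by the resolvent of the tangential Laplacian.
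\end{abstract}

\maketitle

\section{Introduction}
For a damping that is spread over a non-compact manifold but misses some geodesics, the results of \cite{BJ16,Wan20} give logarithmic decay of the energy. They concern Euclidean space and cylindrical or subconic ends, and exclude hyperbolic geometry. We show that in negative curvature the decay is far faster, under a weaker hypothesis which is also necessary. Theorem \ref{T1} gives exponential decay, with an arbitrarily small loss of derivatives, for every thick Lipschitz damping. Theorem \ref{T2} characterises the bounded dampings that produce a uniform rate of decay. Theorem \ref{T3} characterises the measurable sets that observe the Schr\"odinger equation. Theorem \ref{T4} allows trapping in a compact core. All four rest on the estimate in Lemma \ref{Lmor}.

\subsection{Geometric setting}
Let $(M,g)$ be complete, connected and non-compact, of dimension $d\ge2$. We assume bounded geometry: the injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded. Fix $\kappa>0$.

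\begin{definition}[Convex end]
A closed smooth domain $Y\subset M$ is a \emph{convex end} if it is isometric to $[1,\infty)_r\times N$, with $N$ a closed and possibly disconnected manifold, equipped with a metric
\begin{equation}\label{convex}
dr^2+g_r,\qquad \partial_rg_r\ge2\kappa g_r .
\end{equation}
\end{definition}
No warped product structure is assumed. We consider two classes of manifolds.
\begin{itemize}
\item[(H)] $M$ is simply connected, with sectional curvature at most $-\kappa^2$.
\item[(E)] $M$ is the union of a compact set and a convex end.
\end{itemize}
In class (H), Hessian comparison shows that $M\setminus B(o,1)$ is a convex end for \emph{every} point $o$, with $r=d(o,\cdot)$.

\begin{example}
\begin{enumerate}
\item Class (H) contains the real and complex hyperbolic spaces, and the universal cover of every closed manifold of negative curvature.
\item Class (E) contains the asymptotically hyperbolic manifolds. In particular it contains the convex co-compact hyperbolic surfaces, whose funnels have $g_r=\cosh^2r\,d\theta^2$.
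\end{enumerate}
\end{example}

\subsection{Damped Klein-Gordon equations}
Let $\Delta\ge0$ be the Laplace-Beltrami operator, let $H^s$ be the domain of $(1+\Delta)^{s/2}$, and let $0\le a\in L^\infty(M)$. We study
\begin{equation}\label{KG}
(\partial_t^2+\Delta+1+a\partial_t)u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{equation}
It is solved by the contraction semigroup on $X=H^1\times L^2$ generated by
\[
A=\begin{pmatrix}0&1\\-(\Delta+1)&-a\end{pmatrix},\qquad D(A)=H^2\times H^1 .
\]
We measure the energy by $E(u,t)=\|(u(t),\partial_tu(t))\|_X$.

On a compact manifold, a continuous damping gives exponential decay in $X$ exactly under the Geometric Control Condition \cite{RT74,BLR92}. Any non-zero damping gives logarithmic decay for smoother data \cite{Leb96,BM23}. Negative curvature can restore exponential decay with a loss of derivatives. For smooth dampings this was proved under a pressure condition by Schenck \cite{Sch11}. On compact surfaces it was proved without that condition, using the fractal uncertainty principle, by Jin \cite{Jin20} and by Dyatlov, Jin and Nonnenmacher \cite{DJN22}.

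On $\R^d$, Burq and Joly \cite{BJ16} proved logarithmic decay under the Network Control Condition. This asks that $a$ be bounded below on a family of balls of fixed radius that comes within a fixed distance of every point. Wang \cite{Wan20} extended their result to cylindrical and subconic ends, and Wunsch \cite{Wun17} obtained a polynomial rate for periodic dampings. We use the following weaker hypothesis.

\begin{definition}[Thickness]
A function $0\le a\in L^\infty(M)$ is \emph{thick} if there are $\rho\ge1$ and $\gamma>0$ such that $\int_{B(x,\rho)}a\ge\gamma$ for all $x\in M$. A measurable set is thick if its indicator function is thick.
\end{definition}

\begin{theorem}[Exponential decay of energy]\label{T1}
Let $M$ be of class \textup{(H)}, and let $a$ be thick and globally Lipschitz. Then there are $C,c>0$ such that for all $s\in[0,1]$ and $t\ge0$,
\[
E(u,t)\le Ce^{-cst}\|(u_0,u_1)\|_{H^{1+s}\times H^s}.
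\]
\end{theorem}

\begin{theorem}[Rough dampings]\label{T2}
Let $M$ be of class \textup{(H)} and let $0\le a\in L^\infty(M)$. The following are equivalent.
\begin{enumerate}
\item The damping $a$ is thick.
\item $\|e^{tA}\|_{D(A)\to X}\to0$ as $t\to\infty$.
\item There are $C,c>0$ such that $E(u,t)\le Ce^{-cst^{1/3}}\|(u_0,u_1)\|_{H^{1+s}\times H^s}$ for all $s\in[0,1]$ and $t\ge0$.
\end{enumerate}
\end{theorem}

Proposition \ref{Psharp} shows that the loss of derivatives cannot be removed, and that Theorem \ref{T1} is false for general bounded thick dampings. We do not know whether the exponent $1/3$ is optimal. Both theorems also hold without the mass term in \eqref{KG}: the proofs only need $\Delta+1$ to have a positive lower bound, and in class (H) so does $\Delta$.

These questions are closely tied to observability for the Schr\"odinger equation. On $\R$ the observable sets are the thick sets \cite{HWW22,MPS21}. Green and Kleinhenz \cite[Questions 1 and 2]{GK26} ask whether thickness gives observability on $\R^d$, for uniformly continuous observation functions, and polynomial decay of damped waves. On compact hyperbolic surfaces every non-empty open set is observable \cite{Jin18}. Fu, Gong and Wang \cite{FGW26} study non-compact covers of such surfaces, and ask whether observability lifts from the base to a cover. In class (H) there is a complete answer.

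\begin{theorem}[Observable sets]\label{T3}
Let $M$ be of class \textup{(H)}, let $W\in L^\infty(M)$ be real, let $\omega\subset M$ be measurable, and let $T>0$. There is $C>0$ such that
\begin{equation}\label{obs}
\|u\|_{L^2(M)}^2\le C\int_0^T\|e^{-it(\Delta+W)}u\|_{L^2(\omega)}^2\,dt\qquad\text{for all }u\in L^2(M)
\end{equation}
if and only if $\omega$ is thick.
\end{theorem}

In particular, on the universal cover of a closed negatively curved manifold, every periodic set of positive measure is observable in every time.

\begin{theorem}[Convex ends]\label{T4}
Let $M$ be of class \textup{(E)}. Assume there is $\nu\in[0,1)$ such that for each $\chi\in C_c^\infty(M)$ and some $C=C(\chi)$,
\begin{equation}\label{cutoff}
\|\chi(\Delta-\zeta^2)^{-1}\chi\|_{L^2\to L^2}\le C|\zeta|^{\nu-1}\qquad\text{for }\re\zeta\ge C,\ 0<\im\zeta\le\tfrac12 .
\end{equation}
Then the conclusion of Theorem \ref{T3} holds on $M$. Moreover, if $a\in L^\infty$ is thick, then $\|e^{tA}\|_{D(A)\to X}=O(t^{-\delta})$ for every $\delta>0$ with $2\nu\delta<1$.
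\end{theorem}

By \cite[Theorem 2]{BD18}, every convex co-compact hyperbolic surface satisfies \eqref{cutoff} for all $\nu>0$. On these surfaces the observable sets are therefore the thick sets, and thick damping gives decay faster than any power of $t$.

The mechanism is simple. Take polar coordinates about a distant point. Along a geodesic, the tangential frequency of a wave of frequency $\lambda$ is at most $\lambda$, and it decays exponentially away from the turning point. So it exceeds a small constant only for a time $O(\log\lambda)$. At other times the wave is $e^{\pm i\lambda r}$ times a function that is nearly constant on unit balls. Such a wave cannot avoid a thick damping.

To exploit this we must resolve directions to within an angle $1/\lambda$. This is the limit set by the uncertainty principle, where the pseudodifferential calculus has no small remainders. We use the functional calculus of the tangential Laplacian instead, and obtain an exact positive commutator estimate at each tangential scale. The estimate descends from Morawetz multipliers, used on manifolds with ends for instance in \cite{CV02}, and from radial point estimates \cite{Mel94}. Its sign reflects the operator monotonicity of resolvents.

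The paper is arranged as follows. Section 2 proves the Morawetz estimates, and Section 3 combines them with thickness. Section 4 proves Theorem \ref{T1}. Section 5 proves Theorems \ref{T2}--\ref{T4}, and Section 6 gives the counterexamples. The appendix contains the geometric bounds.

\section{Morawetz estimates with operator weights}
Let $Y$ be a convex end and let $\mu$ be the Riemannian measure of $g_1$ on $N$. Write the volume measure on $Y$ as $e^{2\varphi}\,dr\,d\mu$. By Lemma \ref{Lgeo}, $\nabla^2r$, $\nabla\varphi$ and $\Delta\varphi$ are bounded. In class (H) these bounds, and hence all constants below, are independent of the centre $o$.

The map $u\mapsto v=e^\varphi u$ is unitary onto $L^2(Y,dr\,d\mu)$. After this conjugation we use the norm and inner product of that space, linear in the first entry. Integration by parts gives
\begin{equation}\label{conj}
e^\varphi\Delta e^{-\varphi}=-\partial_r^2+L+V,\qquad V=-\Delta\varphi-|\nabla\varphi|^2\in L^\infty .
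\end{equation}
Here $L$ acts on each slice $\{r\}\times N$ as the self-adjoint operator on $L^2(N,\mu)$ with quadratic form
\[
\ell_r(f)=\int_N|\nabla_\perp f|^2\,d\mu ,
\]
where $\nabla_\perp$ is the gradient of $g_r$. The measure $\mu$ does not depend on $r$. Hence \eqref{convex} and the bound on $\nabla^2r$ give, with no lower order terms,
\begin{equation}\label{mono}
2\kappa\,\ell_r\le-\partial_r\ell_r\le C\ell_r .
\end{equation}

For $0<h\le1/2$ and $\tau\ge1$ set
\[
p=-ih\partial_r,\qquad Q=p^2+h^2L-1,\qquad R_\tau=(\tau+L)^{-1},\qquad F_\tau=\tau LR_\tau^2 .
\]
These operators preserve $\mathcal D=C_c^\infty(\{r>1+2\rho\})$, where $\rho$ is the radius in the definition of thickness. The spectral theorem gives
\begin{gather}
\tau R_\tau+LR_\tau=1,\qquad 0\le F_\tau=\tau R_\tau-(\tau R_\tau)^2,\qquad \|L^{1/2}R_\tau\|\le\tau^{-1/2},\notag\\
\tau\partial_\tau(\tau R_\tau)=F_\tau=-\tau\partial_\tau(LR_\tau).\label{dtau}
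\end{gather}
The operator $R_\tau'=[\partial_r,R_\tau]$ satisfies $\ip{R_\tau'f_1}{f_2}=-\int(\partial_r\ell_r)(R_\tau f_1,R_\tau f_2)\,dr$. So by \eqref{mono},
\begin{equation}\label{comm}
\|R_\tau'f\|\le C\tau^{-1/2}\|L^{1/2}R_\tau f\|,\qquad \|[p,\tau R_\tau]\|+\|[p,F_\tau]\|\le Ch .
\end{equation}

\begin{lemma}[Weighted Morawetz estimate]\label{Lmor}
Let $v\in\mathcal D$, let $m=\pm(1+h^2\tau)^{1/2}$, and put $y=R_\tau(m+p)v$. Then
\[
\kappa\|L^{1/2}y\|^2\le h^{-1}\im\ip{Qv}{y}.
\]
\end{lemma}
\begin{proof}
We have $Q=h^2(\tau+L)-(m-p)(m+p)$ and $(m+p)v=(\tau+L)y$. Therefore
\[
\ip{Qv}{y}=h^2\ip{v}{(m+p)v}-m\ip{(\tau+L)y}{y}+\ip{(\tau+L)y}{py}.
\]
The first two terms are real. Integrating by parts in $r$,
\[
\im\ip{Qv}{y}=h\re\ip{(\tau+L)y}{\partial_ry}=-\frac h2\int(\partial_r\ell_r)(y)\,dr .
\]
Now use \eqref{mono}.
\end{proof}

The operator $F_\tau$ selects the region $L\sim\tau$, and there are only $O(\log(1/h))$ dyadic values of $\tau$ to consider. This leads to the next bound.

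\begin{lemma}[Tangential frequency of quasimodes]\label{Ltan}
Let $v\in\mathcal D$ satisfy $\|v\|=1$ and $\|Qv\|\le\eta h$, with $\eta\le1$. Then
\[
\ip{LR_1v}{v}+\|L^{1/2}R_1pv\|^2\le C\big(\eta\log(1/h)+\eta^{1/2}\big).
\]
\end{lemma}
\begin{proof}
Pairing $Qv$ with $v$ gives $\|pv\|^2+\|hL^{1/2}v\|^2\le2$. For $1\le\tau\le h^{-2}$ we have $|m|\le\sqrt2$, so $\|\tau y\|\le C$ in Lemma \ref{Lmor}. Thus $\tau\|L^{1/2}y\|^2\le C\eta$. Adding the estimates for the two signs of $m$, we find
\[
\ip{F_\tau v}{v}+\ip{F_\tau pv}{pv}\le C\eta .
\]
At $\tau=1$ this bounds $\|L^{1/2}R_1pv\|^2$. Integrating against $d\tau/\tau$ and using \eqref{dtau},
\[
\ip{LR_1v}{v}\le C\eta\log(1/h)+\ip{LR_{h^{-2}}v}{v}.
\]
The last term equals $\ip{F_{h^{-2}}^{1/2}v}{hL^{1/2}v}$, which is at most $C\eta^{1/2}$.
\end{proof}

\section{Control from thick sets}
Throughout this section $a\in L^\infty$ is thick. We start with a Poincar\'e inequality that allows two oscillating phases. It plays the role of the two-interval Logvinenko--Sereda inequality in Green's work on the line \cite{Gre20}.

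\begin{lemma}[Poincar\'e inequality]\label{Lpoi}
If $f_\pm\in H^1$ have compact support in $\{r>1+2\rho\}$, then
\[
\sum_\pm\|f_\pm\|^2\le C\|\sqrt a\,(e^{ir/h}f_++e^{-ir/h}f_-)\|^2+C\sum_\pm\|\nabla f_\pm\|^2 .
\]
\end{lemma}
\begin{proof}
1. Let $B=B(x,\rho)$ with $r(x)>1+\rho$. The slices $B\cap\{r=t\}$ have uniformly bounded area. To see this, apply the divergence theorem on $\{r>t\}$ to $\psi\nabla r$, where $\psi$ is a Lipschitz cutoff equal to $1$ on $B$.

For constants $c_\pm$ there is a real $\theta$ such that
\[
|c_+e^{ir/h}+c_-e^{-ir/h}|\ge\max_\pm|c_\pm|\cdot|\sin(2r/h+\theta)| .
\]
By the coarea formula, the part of $B$ where the sine has modulus less than $\eta$ has volume at most $C\eta$. For a small fixed $\eta$, the integral of $a$ over this part is at most $\gamma/2$. Hence
\[
|c_+|^2+|c_-|^2\le C\int_Ba\,|c_+e^{ir/h}+c_-e^{-ir/h}|^2 .
\]

2. Let $c_\pm$ be the Riemannian mean of $f_\pm$ over $B$. The Poincar\'e inequality on balls \cite{Bus82} gives $\int_B|f_\pm-c_\pm|^2\le C\int_B|\nabla f_\pm|^2$. So the claimed inequality holds with all integrals taken over $B$ in Riemannian measure. Since $\nabla\varphi$ is bounded, $dr\,d\mu$ is comparable on $B$ to $e^{-2\varphi(x)}$ times that measure. Multiply by $e^{-2\varphi(x)}$ and integrate over the centres $x$.
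\end{proof}

\begin{lemma}\label{Lthick}
For $v\in\mathcal D$,
\[
\|v\|^2\le C\Big(\ip{av}{v}+\ip{LR_1v}{v}+\|L^{1/2}R_1pv\|^2+h^{-2}\|Qv\|^2+h^2\|v\|^2\Big).
\]
\end{lemma}
\begin{proof}
Put $w_\pm=R_1(1\pm p)v$ and $f_\pm=e^{\mp ir/h}w_\pm$. Then $\|\partial_rf_\pm\|=h^{-1}\|(p\mp1)w_\pm\|$, and
\[
(p\mp1)w_\pm=\pm R_1(Q-h^2L)v-ihR_1'(1\pm p)v .
\]
By \eqref{comm}, $\|\nabla f_\pm\|\le C(h^{-1}\|Qv\|+h\|v\|+\|L^{1/2}w_\pm\|)$. Apply Lemma \ref{Lpoi}, noting that $w_++w_-=2R_1v$. To finish, use $v=R_1v+LR_1v$ and $\|LR_1v\|^2+\|L^{1/2}R_1v\|^2=\ip{LR_1v}{v}$.
\end{proof}

\begin{proposition}[High frequency estimates]\label{Phigh}
Set $\Lambda(\lambda)=\log\lambda$ in class \textup{(H)}, and $\Lambda(\lambda)=\lambda^\nu\log^2\lambda$ under the hypotheses of Theorem \ref{T4}. For all large $\lambda$ and all $u\in H^2(M)$,
\begin{equation}\label{high}
\|u\|\le C\frac{\Lambda(\lambda)}{\lambda}\|(\Delta-\lambda^2)u\|+C\|\sqrt a\,u\| .
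\end{equation}
\end{proposition}
\begin{proof}
By density we may take $u\in C_c^\infty(M)$. Let $h=1/\lambda$ and $f=(\Delta-\lambda^2)u$.

1. Suppose first that $u\in\mathcal D$, and normalise $v=e^\varphi u$ so that $\|v\|=1$. If $\|Qv\|\le ch/\log(1/h)$ for a small constant $c$, Lemmas \ref{Ltan} and \ref{Lthick} give $1\le C\ip{av}{v}$. So in all cases
\[
1\le Ch^{-1}\log(1/h)\|Qv\|+C\|\sqrt a\,v\| .
\]
By \eqref{conj}, $\|Qv\|\le h^2(\|f\|+C)$. This proves \eqref{high} with $\Lambda=\log\lambda$. In class (H) the proof is complete, since we can choose $o$ far from the support of $u$.

2. In class (E), take $\chi_1\in C_c^\infty(M)$ equal to $1$ outside $\{r>2+2\rho\}$. Take a real $\chi\in C_c^\infty(M)$ equal to $1$ near the support of $\chi_1$. The interior energy estimate gives $\|[\Delta,\chi_1]u\|\le C(\lambda\|\chi u\|+\|f\|)$. Applying Step 1 to $(1-\chi_1)u$, we obtain
\[
\|u\|\le C\big(\lambda^{-1}\log\lambda\,\|f\|+\|\sqrt a\,u\|+\log\lambda\,\|\chi u\|\big).
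\]
Let $\varepsilon=\eta\lambda^{1-\nu}/\log^2\lambda$ and $G=(\Delta-\lambda^2-i\varepsilon)^{-1}$. Since $2i\varepsilon GG^*=G-G^*$, hypothesis \eqref{cutoff} gives $\|\chi G\|^2\le C\lambda^{\nu-1}/\varepsilon$. From $u=G(f-i\varepsilon u)$ we get
\[
\log^2\lambda\,\|\chi u\|^2\le C\eta^{-1}\lambda^{2\nu-2}\log^4\lambda\,\|f\|^2+C\eta\|u\|^2 .
\]
The last term is absorbed when $\eta$ is a small constant.
\end{proof}

For constant potentials, the next estimate also follows from the spectral inequality of \cite{DLR26}. We give a compactness argument that covers bounded potentials.

\begin{proposition}[Low frequency estimates]\label{Plow}
For each $K>0$ there is $C$ such that
\[
\|u\|\le C\big(\|(\Delta+W)u\|+\|\sqrt a\,u\|\big)
\]
for all $u\in H^2(M)$ and all real $W$ with $\|W\|_{L^\infty}\le K$.
\end{proposition}
\begin{proof}
1. Otherwise there are $u_n$, $W_n$ and $\varepsilon_n\to0$ such that $\|u_n\|=1$ and the function $e_n=|(\Delta+W_n)u_n|^2+a|u_n|^2$ has integral at most $\varepsilon_n$. Averaging over centres, we find points $x_n$ with
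\[
\int_{B(x_n,\rho+3)}\big(|u_n|^2+\varepsilon_n^{-1}e_n\big)\le C\int_{B(x_n,1)}|u_n|^2\ne0 .
\]
Rescale $u_n$ so that the last integral equals $1$. Then $u_n$ is bounded in $H^2(B(x_n,\rho+2))$.

By bounded geometry, a subsequence of $(M,g,x_n)$ converges smoothly in the pointed sense to some $(M_\infty,g_\infty,x_\infty)$. On $B(x_\infty,\rho+1)$ we may assume that $u_n\to u_\infty$ in $H^1$, and that $W_n$ and $a$ converge weak-$*$ to $W_\infty$ and $a_\infty$. On this ball
\[
(\Delta+W_\infty)u_\infty=0,\qquad u_\infty\not\equiv0,\qquad \int a_\infty|u_\infty|^2=0,\qquad\int a_\infty\ge\gamma .
\]

2. Thus $u_\infty$ vanishes on a set of positive measure. We conclude as in \cite{dFG92}. On balls $B_s$ about a density point of that set, the H\"older, Sobolev and Caccioppoli inequalities give $\|u_\infty\|_{L^2(B_s)}\le o(1)\|u_\infty\|_{L^2(B_{2s})}$ as $s\to0$. So $u_\infty$ vanishes to infinite order there. Aronszajn's strong unique continuation theorem \cite{Aro57} forces $u_\infty\equiv0$, a contradiction.
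\end{proof}

\section{Exponential decay of energy}
Put $P(\zeta)=\Delta+1-\zeta^2+i\zeta a$. We first record the standard passage from $P(\zeta)$ to $A$.

\begin{lemma}\label{Lres}
If $a\in L^\infty$ is thick, then $A$ has no spectrum on $i\R$. Suppose moreover that $|\zeta|\ge1$, $|\im\zeta|\le1$, $K\ge1$, and $\|u\|\le K|\zeta|^{-1}\|P(\zeta)u\|$ for all $u\in H^2$. Then $\|(A-i\zeta)^{-1}\|_{X\to X}\le CK$.
\end{lemma}
\begin{proof}
The adjoint $P(\zeta)^*=P(-\bar\zeta)$ is the complex conjugate of $P(\zeta)$. So $P(\zeta)$ is invertible whenever it is bounded below. The equation $(A-i\zeta)(u,v)=(f_1,f_2)$ is equivalent to
\[
v=i\zeta u+f_1,\qquad P(\zeta)u=-f_2-(a+i\zeta)f_1 ,
\]
so $A-i\zeta$ is then invertible too. For real $\lambda$,
\begin{equation}\label{diss}
\lambda\|\sqrt a\,u\|^2=\im\ip{P(\lambda)u}{u}.
\end{equation}
Together with Proposition \ref{Plow}, this shows that $P(\lambda)$ is bounded below for $\lambda\ne0$. Also $P(0)\ge1$. This proves the first claim.

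For the second, we use
\begin{equation}\label{H1}
\|u\|_{H^1}^2\le|\ip{P(\zeta)u}{u}|+C|\zeta|^2\|u\|^2 .
\end{equation}
It bounds $P(\zeta)^{-1}$ by $CK$ from $L^2$ to $H^1$, and by duality from $H^{-1}$ to $L^2$. Since
\[
\zeta^2P(\zeta)^{-1}f_1=P(\zeta)^{-1}(\Delta+1+i\zeta a)f_1-f_1,
\]
we obtain $\|u\|\le CK|\zeta|^{-1}\|(f_1,f_2)\|_X$. This bounds $\|v\|$, and \eqref{H1} bounds $\|u\|_{H^1}$.
\end{proof}

Exponential decay requires a resolvent bound in a strip, which does not follow from \eqref{high}. We obtain it by following the mass from the incoming radial direction $p=1$ to the outgoing one $p=-1$. Lemma \ref{Lmor} supplies a differential inequality in $\tau$ for each half of this journey.

\begin{proposition}[Resolvent bound in a strip]\label{Pstrip}
Under the hypotheses of Theorem \ref{T1} there are $\sigma_0,\lambda_0>0$ such that $\|u\|\le\|P(\zeta)u\|$ for all $u\in H^2$, whenever $|\re\zeta|\ge\lambda_0$ and $|\im\zeta|\le\sigma_0$.
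\end{proposition}
\begin{proof}
1. We set up a contradiction. By complex conjugation we may take $\zeta=h^{-1}+i\sigma$ with $|\sigma|\le\sigma_0$, where $\sigma_0\le\min(\kappa/32,1/2)$ is to be chosen. Suppose that $u\in C_c^\infty(M)$ has $\|u\|=1$ and $\|P(\zeta)u\|\le1$. Choose $o$ so that $v=e^\varphi u\in\mathcal D$, and put $b=a-2\sigma$. Below, constants are independent of $h,\tau,\sigma_0$ and $u$, and $\tau$ ranges over $[1,h^{-2}]$.

By \eqref{conj},
\begin{equation}\label{eqv}
Qv=-ihbv+O_{L^2}(h^2).
\end{equation}
Pairing with $v$ gives
\begin{equation}\label{basic}
\|pv\|\le C,\qquad\ip{bv}{v}=O(h),\qquad\ip{av}{v}+\|bv\|^2\le C(\sigma_0+h).
\end{equation}
Lemma \ref{Lmor} becomes
\begin{equation}\label{master}
\kappa\tau\|L^{1/2}R_\tau(m+p)v\|^2+\re\ip{bv}{\tau R_\tau(m+p)v}\le Ch .
\end{equation}

We also need the sign of the damping term. Let $f\in\mathcal D$ and $y=R_\tau f$. As $a\ge0$ is Lipschitz, $\re\ip{ay}{Ly}\ge-C\|y\|\|L^{1/2}y\|$. Moreover
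\[
2\tau^{3/2}\|y\|\|L^{1/2}y\|\le\tau^2\|y\|^2+\tau\|L^{1/2}y\|^2=\ip{\tau R_\tau f}{f}\le\|f\|^2 .
\]
Substituting $f=\tau y+Ly$, we deduce
\begin{align}
\re\ip{af}{\tau R_\tau f}&\ge\tau^2\ip{ay}{y}-C\tau^{-1/2}\ip{\tau R_\tau f}{f},\label{sign1}\\
\re\ip{af}{LR_\tau f}&\ge-C\tau^{-1/2}\|f\|^2.\label{sign2}
\end{align}

2. We derive an inequality for the incoming part $w=(1+p)v$. Put
\[
y_\tau=R_\tau w,\qquad I(\tau)=\ip{\tau R_\tau w}{w}=\tau^2\|y_\tau\|^2+\tau\|L^{1/2}y_\tau\|^2 .
\]
By \eqref{dtau}, $\tau I'(\tau)=\ip{F_\tau w}{w}=\tau\|L^{1/2}y_\tau\|^2\ge0$.

Let $\Phi$ be $F_\tau$ or $b\tau R_\tau$. In both cases $[p,\Phi]=O(h)$, by \eqref{comm} and the Lipschitz bound on $a$. The identity $2w=(1+p)w+h^2Lv-Qv$ then gives
\begin{equation}\label{square}
2\ip{\Phi w}{v}=\ip{\Phi w}{w}+h^2\ip{\Phi Lv}{v}+O(h).
\end{equation}
Take $m=1+\delta>0$ in \eqref{master}, so that $(m+p)v=w+\delta v$ and $h^2\tau=\delta(2+\delta)$. By \eqref{square} with $\Phi=F_\tau$,
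\begin{align*}
\tau\|L^{1/2}R_\tau(w+\delta v)\|^2&=(1+\delta)\ip{F_\tau w}{w}+\delta h^2\ip{F_\tau Lv}{v}+\delta^2\ip{F_\tau v}{v}+O(h)\\
&\ge\tau I'(\tau)+\delta^2\ip{LR_\tau v}{v}-Ch .
\end{align*}
Here we used $h^2F_\tau L\ge\delta L^2R_\tau^2$ and $L^2R_\tau^2+F_\tau=LR_\tau$. By \eqref{square} with $\Phi=b\tau R_\tau$, together with $\tau R_\tau=1-LR_\tau$ and \eqref{basic},
\[
\re\ip{bv}{\tau R_\tau(w+\delta v)}=\tfrac12\re\ip{bw}{\tau R_\tau w}+\tfrac12\delta^2\re\ip{bv}{LR_\tau v}+O(h).
\]
Now $\delta^2\tau^{-1/2}\le h^4\tau^{3/2}\le h$. So by \eqref{sign2}, the second term on the right is at least $-\sigma_0\delta^2\ip{LR_\tau v}{v}-Ch$. Since $\sigma_0\le\kappa$, \eqref{master} yields
\begin{equation}\label{in}
\kappa\tau I'(\tau)+\tfrac12\re\ip{aw}{\tau y_\tau}\le\sigma_0I(\tau)+Ch .
\end{equation}
By \eqref{sign1}, this implies
\begin{equation}\label{in2}
\kappa\tau I'(\tau)+\tfrac12\tau^2\ip{ay_\tau}{y_\tau}\le(\sigma_0+C\tau^{-1/2})I(\tau)+Ch .
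\end{equation}

3. We use thickness to show that
\begin{equation}\label{I1}
I(1)\le C\big(\ip{ay_1}{y_1}+I'(1)+\sigma_0^2I(1)+h^2\big).
\end{equation}
By \eqref{eqv},
\[
(p-1)y_1=R_1(Q-h^2L)v-ihR_1'w=-ihR_1bv-ihR_1'w+O(h^2).
\]
Substitute $2v=w-(p-1)v$ in the term $R_1bv$, and commute $p-1$ to the left. The function $\tilde y=y_1-\frac{ih}2R_1bv$ then satisfies
\[
(p-1)\tilde y=-\tfrac{ih}2R_1bw-ihR_1'w+O(h^2).
\]
For any $f$ we have $\ip{R_1bw}{f}=\ip{by_1}{R_1f}+\ip{\nabla_\perp y_1}{\nabla_\perp(bR_1f)}$. Together with \eqref{comm}, this gives
\[
\|R_1bw\|+\|R_1'w\|\le C\big(\|by_1\|+\|L^{1/2}y_1\|\big).
\]
Both $\tilde y-y_1$ and $L^{1/2}(\tilde y-y_1)$ are $O(h)$. Lemma \ref{Lpoi} with $f_+=e^{-ir/h}\tilde y$ and $f_-=0$ now gives \eqref{I1}.

4. We show that the incoming part is polynomially small. Let $\tau_0$ be large and $\eta=\tau_0^{-1/2}$, and assume $\sigma_0,h\le\eta$. Write $I_0=I(\tau_0)$ and $y=y_{\tau_0}$, and suppose that $I_0\ge h/\eta$. By \eqref{in2},
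\[
\tau_0\|L^{1/2}y\|^2+\tau_0^2\ip{ay}{y}\le C\eta I_0 .
\]
For $\tau\le\tau_0$ we have $\|\tau y_\tau\|^2\le I_0$ and $\|\nabla_\perp(a\tau y_\tau)\|^2\le C\tau_0I_0$. As $w=\tau_0y+Ly$, it follows that $|\ip{aw}{\tau y_\tau}|\le C\eta^{1/2}I_0$. So \eqref{in} gives $\tau I'(\tau)\le C\eta^{1/2}I_0$ on $[1,\tau_0]$. With $\theta=\eta^{1/2}\log\tau_0$, we get
\[
I'(1)+\big(I_0-I(1)\big)\le C\theta I_0 .
\]
Since $0\le\tau_0R_{\tau_0}-R_1\le1$, we have $\|\tau_0y-y_1\|^2\le I_0-I(1)$. Hence $\ip{ay_1}{y_1}\le C\theta I_0$. Then \eqref{I1} gives $I(1)\le C\theta I_0$, and so $I_0\le C\theta I_0$. This is impossible for large $\tau_0$.

Fix such a $\tau_0$, so that $I(\tau_0)\le\tau_0^{1/2}h$. Gr\"onwall's lemma applied to \eqref{in2} on $[\tau_0,h^{-2}]$ gives $I(h^{-2})\le Ch^{-2\sigma_0/\kappa}h\log(1/h)$. As $I$ is increasing, for small $h$ we conclude that
\begin{equation}\label{small}
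I(\tau)\le h^{1/2},\qquad\|\tau R_\tau w\|\le h^{1/4},\qquad\|F_\tau^{1/2}w\|\le h^{1/4}.
\end{equation}

5. We turn to the outgoing part. Put $J(\tau)=\ip{LR_\tau v}{v}$, so that $-\tau J'(\tau)=\ip{F_\tau v}{v}$. Take $m<0$ in \eqref{master}. Then $(m+p)v=w-kv$ with $2\le k\le3$, and \eqref{small} gives
\[
\kappa k\ip{F_\tau v}{v}-\re\ip{bv}{\tau R_\tau v}\le Ch^{1/4}.
\]
Since $\ip{bv}{v}=O(h)$, we obtain
\begin{equation}\label{out}
-\kappa\tau J'(\tau)+\re\ip{bv}{LR_\tau v}\le Ch^{1/4}.
\end{equation}
At $\tau=h^{-2}$, the identity $h^2Lv=Qv+(1-p)w$ and \eqref{small} give
\[
J(h^{-2})=\ip{\tau R_\tau w}{(1-p)v}+O(h)=O(h^{1/4}).
\]
By \eqref{sign2}, \eqref{out} and $\sigma_0\le\kappa/32$,
\[
(\tau^{1/16}J)'\ge-C\tau^{-15/16}\big(\tau^{-1/2}+h^{1/4}\big).
\]
Integrating from $\tau_1=1/\sigma_0$ to $h^{-2}$, we find $J(\tau_1)\le C\sigma_0^{1/2}+Ch^{1/8}$. On $[1,\tau_1]$ we use instead $|\ip{bv}{LR_\tau v}|\le\|bv\|$ and \eqref{basic} in \eqref{out}. For fixed $\sigma_0$ and $h\to0$, this gives
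\[
J(1)\le C\sigma_0^{1/2}\log(1/\sigma_0)+o(1).
\]

6. Finally we apply Lemma \ref{Lthick} to $v$. Since $pv=w-v$, we have $\|L^{1/2}R_1pv\|^2\le2I(1)+2J(1)$. By \eqref{eqv} and \eqref{basic}, $\ip{av}{v}+h^{-2}\|Qv\|^2\le C(\sigma_0+h)$. Therefore
\[
1\le C\sigma_0^{1/2}\log(1/\sigma_0)+o(1).
\]
This is a contradiction if we take first $\sigma_0$ and then $h$ small. The estimate thus holds on $C_c^\infty(M)$, and by density on $H^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{Lres} and Proposition \ref{Pstrip}, there is $\sigma_1\in(0,1)$ such that $(z-A)^{-1}$ is holomorphic and $O(1+|z|)$ on $|\re z|\le\sigma_1$. Here bounded $\im z$ is covered by the openness of the resolvent set. Shift the contour in
\[
e^{tA}(1-A)^{-3}=\frac1{2\pi i}\int_{\re z=\sigma_1}e^{tz}(1-z)^{-3}(z-A)^{-1}\,dz
\]
to $\re z=-\sigma_1$. This gives $\|e^{tA}(1-A)^{-3}\|\le Ce^{-\sigma_1t}$.

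For $U\in D(A)$ and $0<\varepsilon\le1$, put $U_\varepsilon=(1-\varepsilon A)^{-3}U$. Then $\|U-U_\varepsilon\|\le3\varepsilon\|AU\|$ and $\|(1-A)^3U_\varepsilon\|\le C\varepsilon^{-3}\|U\|$. Taking $\varepsilon=e^{-\sigma_1t/4}$ proves the theorem for $s=1$. The remaining cases follow by interpolation with $\|e^{tA}\|_{X\to X}\le1$.
\end{proof}

\section{Rough dampings and observability}
We use the following theorem of Batty and Duyckaerts \cite[Theorem 1.5]{BD08}. Suppose $A$ generates a bounded semigroup and has no spectrum on $i\R$. Suppose also that $\|(A-i\lambda)^{-1}\|\le K(|\lambda|)$ for real $\lambda$, with $K$ continuous and increasing. Then for large $t$,
\begin{equation}\label{BDu}
\|e^{tA}(1-A)^{-1}\|\le\frac{C}{K_{\log}^{-1}(t/C)},\qquad K_{\log}(\lambda)=K(\lambda)\log\big((1+K(\lambda))(1+\lambda)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2} and of the decay in Theorem \ref{T4}]
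1. Let $a$ be thick. For large $\lambda$, Proposition \ref{Phigh} gives
\[
\|u\|\le C\lambda^{-1}\Lambda(\lambda)\|P(\lambda)u\|+C\Lambda(\lambda)\|\sqrt a\,u\| .
\]
By \eqref{diss}, $\|u\|\le C\lambda^{-1}\Lambda(\lambda)^2\|P(\lambda)u\|$. Lemma \ref{Lres} and complex conjugation then allow $K(\lambda)=C\Lambda(2+\lambda)^2$ in \eqref{BDu}.

In class (H) we have $K_{\log}(\lambda)\le C\log^3(2+\lambda)$. This gives (3) for $s=1$, and interpolation gives the other values of $s$. Under the hypotheses of Theorem \ref{T4} we have $K_{\log}(\lambda)\le C(2+\lambda)^{2\nu}\log^5(2+\lambda)$, which gives the stated polynomial rates.

2. Clearly (3) implies (2). Suppose that $a$ is not thick. Choose $x_n$ with $\int_{B(x_n,n)}a\to0$, and let $\psi_n=\max(0,1-d(x_n,\cdot))$. The $L^2$ and $H^1$ norms of $\psi_n$ are comparable to $1$. The Sobolev embedding $H^1\subset L^q$ holds for some $q>2$. So by H\"older's inequality,
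\begin{equation}\label{holes}
\sup_{\|f\|_{H^1}\le1}\int_{B(x_n,n)}a|f|^2\to0 .
\end{equation}
Let $u_n$ solve the undamped equation with data $U_n=(0,\psi_n)$. Then $\partial_tu_n$ is bounded in $H^1$ and supported in $\overline{B(x_n,1+t)}$. By \eqref{holes}, $\|a\partial_tu_n\|\to0$ uniformly on bounded time intervals. Duhamel's formula gives $\|e^{tA}U_n\|_X-\|U_n\|_X\to0$ for each $t$. As $U_n$ is bounded in $D(A)$, (2) fails.
\end{proof}

The passage from resolvent estimates to observability follows \cite{BZ04,Mil05}; see also \cite{GK26} for arbitrarily small times. To remove the low frequencies we use analyticity in time, an idea that appears in \cite{BZ25}.

\begin{proof}[Proof of Theorem \ref{T3} and of the observability in Theorem \ref{T4}]
Adding a constant to $W$, we may assume $H=\Delta+W\ge0$.

1. Suppose that $\omega$ is not thick. Take $x_n$ and $\psi_n$ as above, with $a=1_\omega$. The solutions $u_n=e^{-itH}\psi_n$ are bounded in $H^1$. Let $\chi$ vanish on $B(x_n,1)$, equal $1$ outside $B(x_n,n)$, and satisfy $0\le\chi\le1$ and $|\nabla\chi|\le C/n$. Then $|\partial_t\|\chi u_n\|^2|\le C/n$. Together with \eqref{holes}, this shows that $\int_0^T\|u_n\|_{L^2(\omega)}^2\,dt\to0$. So \eqref{obs} fails.

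2. Now let $\omega$ be thick. Propositions \ref{Phigh} and \ref{Plow} give, for all real $z$,
\[
\|u\|\le k(z)\|(H-z)u\|+C\|u\|_{L^2(\omega)},
\]
with $k$ bounded and $k(z)\to0$ as $|z|\to\infty$. Let $U(t)=e^{-itH}u$ and $\chi\in C_c^\infty(\R)$, and write $\hat f(z)=\int e^{itz}f(t)\,dt$. Then $(H-z)\widehat{\chi U}=-i\widehat{\chi'U}$, so
\begin{equation}\label{FT}
\|\widehat{\chi U}(z)\|^2\le2k(z)^2\|\widehat{\chi'U}(z)\|^2+C\|\widehat{\chi U}(z)\|_{L^2(\omega)}^2 .
\end{equation}
Integrate in $z$ and use Plancherel's theorem. If $\chi$ is a sufficiently dilated bump function, the term with $\chi'$ is absorbed. This proves \eqref{obs} for some large time $T_0$.

Next fix a non-zero $\chi\in C_c^\infty(0,T)$, and use \eqref{FT} only for $|z|$ so large that the same term is absorbed. For the remaining $z$, use $\widehat{\chi U}(z)=\hat\chi(z-H)u$. We obtain
\begin{equation}\label{weak}
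\|u\|^2\le C\int_0^T\|U(t)\|_{L^2(\omega)}^2\,dt+C\|(1+H)^{-1}u\|^2 .
\end{equation}

3. Suppose that \eqref{obs} fails in time $T$. Then there are $u_n$ with $\|u_n\|=1$ and $\int_0^T\|e^{-itH}u_n\|^2_{L^2(\omega)}\,dt\to0$. By \eqref{weak} there are $K,c>0$ such that $\|1_{[0,K]}(H)u_n\|\ge c$ for large $n$. Choose $\theta\in C_c^\infty(0,T/2)$ with $|\hat\theta|\ge1/2$ on $[-K,K]$, and put
\[
\tilde u_n=\int\theta(s)e^{-isH}u_n\,ds,\qquad G_n(t)=1_\omega e^{-itH}\tilde u_n .
\]
Then $\|\tilde u_n\|\ge c/2$, while $\tilde u_n$ and $H\tilde u_n$ are bounded in $L^2$. So the $L^2$-valued functions $G_n$ are holomorphic in $\im t<0$, and they are uniformly bounded and uniformly Lipschitz on $\im t\le0$.

They tend to $0$ uniformly on $[0,T/2]$. By the two-constants theorem for the subharmonic functions $\log\|G_n\|$, they tend to $0$ locally uniformly in $\im t<0$. By the Lipschitz bound, they tend to $0$ uniformly on $[0,T_0]$. This contradicts observability in time $T_0$.
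\end{proof}

\section{Sharpness on hyperbolic space}
Write $\mathbb H^d$ as $\R_r\times\R^{d-1}_x$ with metric $dr^2+e^{2r}dx^2$. The set $\mathcal T=\{e^r|x|<1\}$ is a tube of constant radius about a geodesic. Its complement is thick.

\begin{proposition}\label{Psharp}
\begin{enumerate}
\item If $a$ vanishes on $\mathcal T$, then $\log\lambda$ in \eqref{high} cannot be replaced by $o(\log\lambda)$, and $\|e^{tA}\|_{X\to X}=1$ for all $t\ge0$.
\item There is a thick set $\omega$ such that, for $a=1_\omega$, some $C>0$ and some sequence $t_n\to\infty$,
\[
\|e^{t_nA}\|_{D(A)\to X}\ge\exp(-Ct_n^{2/3}).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
1. Let $T=\frac14\log\lambda$. Fix non-zero real functions $\chi\in C_c^\infty(-1,0)$ and $\psi\in C_c^\infty(\{|x|<1\})$, and put $\alpha(r)=\chi(r/T)$. Consider $u=e^{-(d-1)r/2}v(r)\psi(x)$, with $v$ supported in $[-T,0]$. It is supported in $\mathcal T$, and $e^{-2r}\le\lambda^{1/2}$ on its support. If $a$ depends only on $r$ there, then
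\begin{equation}\label{oneD}
\frac{\|P(\lambda)u\|}{\|u\|}\le\frac{\|-v''-\lambda^2v+i\lambda av\|}{\|v\|}+C\lambda^{1/2}.
\end{equation}
Suppose that $\|P(\lambda)u\|\le\varepsilon\lambda\|u\|$ with $\varepsilon\le1$. Then $U=(u,i\lambda u)$ satisfies $\|(A-i\lambda)U\|_X\le\varepsilon\|U\|_X$, and hence
\begin{equation}\label{quasi}
\|e^{tA}U\|_X\ge(1-\varepsilon t)\|U\|_X,\qquad\|U\|_{D(A)}\le C\lambda\|U\|_X .
\end{equation}
If $a=0$ on $\mathcal T$, the choice $v=\alpha\sin\lambda r$ gives $\varepsilon=C/T$. This proves (1).

2. For (2) we place the damping at the nodes of this standing wave. Let $\delta=T^{-1/2}$ and $a_\delta(\theta)=1_{\{|\sin\theta|<\delta\}}$. As $a_\delta$ is even, we can write
\[
a_\delta\sin\theta=s_\delta\sin\theta+G_1,\qquad a_\delta\cos\theta=c_\delta\cos\theta+G_2 .
\]
Here $s_\delta=O(\delta^3)$, $c_\delta$ is comparable to $\delta$, and the $G_j$ are bounded, $2\pi$-periodic and orthogonal to $e^{\pm i\theta}$. Choose periodic solutions of $-g_j''-g_j=G_j$ that are uniformly bounded in $C^1$. Put $\beta=-2i\alpha'/c_\delta=O(T^{-1/2})$ and
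\[
v=\alpha\sin\lambda r+\beta\cos\lambda r-i\lambda^{-1}\big(\alpha\,g_1(\lambda r)+\beta\,g_2(\lambda r)\big).
\]
In the next expression, the terms with $G_j$ cancel, and so do the terms of order $\lambda$ with $\cos\lambda r$:
\[
-v''-\lambda^2v+i\lambda a_\delta(\lambda r)v=\lambda(2\beta'+is_\delta\alpha)\sin\lambda r+O(1)=O(\lambda T^{-3/2}).
\]
Also $\|v\|^2$ is comparable to $T$. So if $a=a_\delta(\lambda r)$ on $\mathcal T\cap\{-T\le r\le0\}$, then \eqref{oneD} gives $\varepsilon=CT^{-3/2}$. At time $t=1/(2\varepsilon)$, \eqref{quasi} yields
\[
\|e^{tA}\|_{D(A)\to X}\ge c/\lambda\ge\exp(-Ct^{2/3}).
\]
The isometries $(r,x)\mapsto(r+r_0,e^{-r_0}x)$ preserve $\mathcal T$. We can therefore carry out this construction for a sequence $\lambda_n\to\infty$ in disjoint parts of $\mathcal T$, and set $a=1$ everywhere else.
\end{proof}

\appendix
\section{Convex ends of bounded geometry}
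\begin{lemma}\label{Lgeo}
On a convex end of $M$, the tensors $\nabla^kr$ for $1\le k\le4$, $\nabla\varphi$ and $\nabla^2\varphi$ are bounded. In class \textup{(H)} the bounds are independent of the centre $o$.
\end{lemma}
\begin{proof}
1. On $\{r=1\}$ these tensors are bounded by compactness. In class (H) the bounds there are uniform in $o$, because the metric in normal coordinates on $B(o,2)$ is uniformly bounded with all its derivatives \cite{Eic91}.

The symmetric endomorphism $S=\nabla^2r$ annihilates $\partial_r$, and $S\ge\kappa$ on $\partial_r^\perp$. The Riccati equation says that $\nabla_{\partial_r}S+S^2$ is a curvature term. So $S$ is also bounded above.

2. Let $Z$ be a covariant $k$-tensor, $k\ge1$, with the following properties:
\begin{enumerate}
\item[(a)] each contraction of $Z$ with $\partial_r$ is bounded;
\item[(b)] $\nabla_{\partial_r}Z+\sum_{j=1}^kZ(\,\cdot\,,\dots,S\,\cdot\,,\dots,\,\cdot\,)$ is bounded, where $S$ acts in the $j$-th slot.
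\end{enumerate}
The projection onto $\partial_r^\perp$ is parallel along the rays and commutes with $S$. Hence the restriction $Z_\perp$ of $Z$ to $\partial_r^\perp$ satisfies
\[
\tfrac12\partial_r|Z_\perp|^2\le-k\kappa|Z_\perp|^2+C|Z_\perp| .
\]
So $Z$ is bounded in terms of its values on $\{r=1\}$.

3. Apply Step 2 to $Z=\nabla^kr$, first for $k=3$ and then for $k=4$. Differentiating $|\nabla r|^2=1$ a total of $k-1$ times gives (a), and differentiating it $k$ times gives (b). All other terms are products of derivatives of $r$ of order less than $k$ and of derivatives of the curvature, the latter arising when covariant derivatives are commuted. These are already known to be bounded.

Finally apply Step 2 to $Z=\nabla^k\varphi$ for $k=1,2$. Conditions (a) and (b) follow in the same way from the transport equation $\langle\nabla r,\nabla\varphi\rangle=\frac12\operatorname{tr}S$. Its first two derivatives involve derivatives of $r$ of order at most $4$.
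\end{proof}

\end{document}
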